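# Negatively curved manifolds with sphere boundary and no nonpositively curved Riemannian metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge4$ we construct a closed smooth $n$-manifold with a locally CAT(−1) metric, whose universal cover has boundary $S^{n-1}$, and which admits no Riemannian metric of nonpositive sectional curvature. This answers a question of Davis, Januszkiewicz and Lafont. The main step is an embedding theorem: every finite piecewise hyperbolic locally CAT(−1) 2-complex embeds, with locally convex image, in a closed locally CAT(−1) PL manifold of each dimension $n\ge4$.

## 1. Introduction

In dimensions 2 and 3, a closed manifold with a locally CAT(−1) metric also has a negatively curved Riemannian metric, by uniformization and geometrization. In general there are two evident necessary conditions: the manifold must be smoothable, and the boundary at infinity of its universal cover must be a sphere. In the concluding section of [DJL], Davis, Januszkiewicz and Lafont asked whether anything else can go wrong.

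**Question.** Is there a closed smooth locally CAT(−1) manifold $M^n$ with $\partial_\infty\widetilde M\cong S^{n-1}$ that supports no Riemannian metric of nonpositive sectional curvature?

The best previous results known to me are these.

* For $n\ge5$, Davis–Januszkiewicz [DJ] and Charney–Davis [CD] give locally CAT(−1) manifolds with no such Riemannian metric. Their boundaries are not spheres.
* For $n=4k\ge8$ there are examples with sphere boundary, but they are not smoothable ([BLW, §5], [DJL, §2.1]).
* For $n\ge8$, Farrell–Lafont [FL, Corollary 1.5] give smooth examples with sphere boundary and an involution that is not homotopic to an isometric involution of any negatively curved Riemannian metric. This obstructs only equivariant metrics.
* For $n=4$, [DJL], Stadler [St] and Sathaye [Sa] give locally CAT(0) manifolds with no nonpositively curved Riemannian metric. Their obstructions use subgroups $\mathbb Z^2$, so they do not apply to hyperbolic groups.

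We answer the question in every dimension $n\ge4$. A *Hadamard manifold* is a complete simply connected Riemannian manifold of nonpositive sectional curvature.

**Theorem A.** For every $n\ge4$ there is a closed smooth $n$-manifold $M$ with a piecewise hyperbolic, locally CAT(−1) metric such that:

1. $\widetilde M$ is homeomorphic to $\mathbb R^n$, and $\partial_\infty\widetilde M$ is homeomorphic to $S^{n-1}$.
2. $\pi_1M$ has an infinite quasiconvex subgroup with property (T) that fixes a point in every isometric action on a Hadamard manifold.
3. No finite-index subgroup of $\pi_1M$ embeds in the fundamental group of a complete Riemannian manifold of nonpositive sectional curvature, of any dimension.

In particular, no finite cover of $M$ is homotopy equivalent to a complete nonpositively curved Riemannian manifold. The main work is in the following theorem.

**Theorem B.** Let $P$ be a finite connected piecewise hyperbolic simplicial 2-complex that is locally CAT(−1), and let $n\ge4$. Then there are a closed connected smoothable PL $n$-manifold $M$ with a piecewise hyperbolic locally CAT(−1) metric, and an embedding $P\to M$ with locally convex image. Hence $\pi_1P$ is a quasiconvex subgroup of a torsion-free hyperbolic group with boundary $S^{n-1}$.

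Here "smoothable" means homeomorphic to a smooth manifold. For $n\le7$ the smooth structure is compatible with the PL structure.

Theorem A gives a hyperbolic group with boundary $S^3$ that contains an infinite Kazhdan group. The earlier examples with sphere boundary that I know of have $n\ge8$; see [LR, Remark 5.6] and the quaternionic hyperbolic lattices. Manning–Ruffoni [MR] obtained examples with Pontryagin sphere boundary by embedding Kazhdan 2-complexes in 3-pseudomanifolds.

Theorem B also applies to the piecewise hyperbolic 2-complex with non-sofic fundamental group in the preprint of Sandhu–Thom [ST], which builds on OpenAI's non-residually finite hyperbolic group. Soficity passes to subgroups, so we obtain the following. Nothing else in this paper depends on [ST].

**Corollary C.** For every $n\ge4$ there is a closed smooth locally CAT(−1) $n$-manifold with boundary at infinity $S^{n-1}$ whose fundamental group is not sofic, and hence is neither residually finite nor linear.

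**Method.** The strategy resembles that of Farrell and Lafont [FL]. One hyperbolizes a PL manifold together with a subcomplex. The links of the manifold are PL spheres, so the boundary at infinity is a sphere. The subcomplex becomes totally geodesic, and its links are chosen to be incompatible with Riemannian geometry.

In [FL] such a link is a knot, and an involution is needed to detect it in a hypothetical Riemannian metric. Here the link is an expander graph. The fixed-point argument of Wang [Wa] and Izeki–Nayatani [IN] detects this from the fundamental group alone.

The difficulty is that strict hyperbolization replaces triangles by more complicated surfaces, which destroys the fixed-point property. We therefore construct a strict hyperbolization that keeps a given 2-complex intact. For nonpositive curvature, a relative hyperbolization is due to Hu [Hu]. Cutting arithmetic manifolds along congruence hypersurfaces is an idea of Millson [Mi] and Charney–Davis [CD]. The new ingredients are a compatible family of such manifolds for triangles of different shapes (§4), and a gluing that enlarges all unwanted angles (§5).

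## 2. Preliminaries

We use the following known results.

**(F1)** A finite piecewise hyperbolic complex is locally CAT(−1) if and only if its Euclidean tangent cones are CAT(0). The Euclidean cone $C(G)$ on a finite metric graph $G$ is CAT(0) if and only if all cycles of $G$ have length at least $2\pi$ [BH, II.3.14, II.5.2, II.5.6].

**(F2)** Gluing two complete CAT(0) spaces along isometric closed convex subsets gives a CAT(0) space [BH, II.11.1].

**(F3)** A locally isometric embedding between compact connected locally CAT(0) length spaces is $\pi_1$-injective. It lifts to an isometric embedding of the universal covers [BH, II.4.14].

**(F4)** If a finite connected piecewise hyperbolic locally CAT(−1) complex is a closed PL $n$-manifold, its universal cover is homeomorphic to $\mathbb R^n$ and has boundary $S^{n-1}$ [DJ, §3b].

**(F5)** For a rational representation of a reductive $\mathbb Q$-group, the points of a lattice that lie in a closed orbit form finitely many orbits under an arithmetic subgroup preserving the lattice. Arithmetic subgroups of orthogonal groups of anisotropic forms are cocompact [BHC, Theorem 6.9, §§11–12].

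**(F6)** PL manifolds of dimension at most 7 have compatible smooth structures [HM]. If $M$ is a closed topological manifold of dimension at least 5 and some $M\times\mathbb R^m$ is smoothable, then $M$ is smoothable [KS, Essay I, Theorem 5.1].

A subgraph $G'$ of a metric graph $G$ is *$\pi$-convex* if it contains every embedded arc of length less than $\pi$ whose endpoints lie in $G'$. In that case $C(G')$ is convex in $C(G)$. The cone on the empty graph is a point.

Let $\Lambda$ be a finite flag complex. Let $G$ be a full subcomplex of dimension at most 1, with positive edge lengths, and let $U$ be the set of vertices outside $G$. For $s\in U$ put $G_s=G\cap\operatorname{lk}(s)$. Define

$$C(\Lambda;G)=\bigcup_{\alpha\in\Lambda}C(\alpha\cap G)\times[0,\infty)^{\alpha\cap U}\ \subset\ C(G)\times\mathbb R^U,$$

with the induced length metric. The union includes the empty simplex.

**Lemma 2.1.** Suppose that

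1. all cycles of $G$ have length at least $2\pi$;
2. each $G_s$ is $\pi$-convex in $G$;
3. if $s,s'\in U$ are adjacent, one of $G_s,G_{s'}$ contains the other.

Then $C(\Lambda;G)$ is CAT(0), and $C(G)$ is a convex subspace of it.

*Proof.* By flagness, $C(\Lambda;G)$ consists of the pairs $(x,y)$ with $y\ge0$ such that $\operatorname{supp}y$ spans a simplex and $x\in C(G_s)$ for every $s\in\operatorname{supp}y$.

We use induction on $|U|$, starting from (F1). Choose $s\in U$ and let $\Lambda'$ be the subcomplex spanned by the other vertices. By induction, $C'=C(\Lambda';G)$ is CAT(0). The space $C(\Lambda;G)$ is obtained from $C'$ by attaching $A\times[0,\infty)$ along

$$A=\{(x,y)\in C' : x\in C(G_s),\ \operatorname{supp}y\subset\operatorname{lk}(s)\}.$$

Let $\pi_s$ be the nearest-point projection $C(G)\to C(G_s)$. Put $R(x,y)=(\pi_sx,y')$, where $y'$ is obtained from $y$ by setting the coordinates not adjacent to $s$ equal to zero.

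We claim that $R(C')\subset A$. Let $s'\in\operatorname{supp}y'$, so that $x\in C(G_{s'})$. If $G_{s'}\subset G_s$, then $\pi_sx=x$. Otherwise $\pi_sx\in C(G_s)\subset C(G_{s'})$. In both cases $\pi_sx\in C(G_{s'})$, which proves the claim.

So $R$ retracts $C'$ onto $A$ without increasing lengths. Geodesics in $C'$ are unique, so $A$ is convex and (F2) applies. Likewise, the retraction $(x,y)\mapsto(x,0)$ shows that $C(G)$ is convex. ∎

## 3. The triangulation and its metric

Sections 3–6 prove Theorem B. Fix $P$ and $n$.

First embed $P$ piecewise linearly in a closed smoothable PL $n$-manifold. For $n\ge5$, use general position in $S^n$.

For $n=4$, a general position map to $S^4$ is an embedding except for finitely many transverse double points between interiors of triangles. Each has a neighbourhood $D^2\times D^2$ that meets the image in $(D^2\times0)\cup(0\times D^2)$. Replace this neighbourhood by $(S^2\times S^2)\setminus\operatorname{int}(D^2\times D^2)$. There the two boundary circles bound the disjoint discs $(S^2\setminus\operatorname{int}D^2)\times0$ and $0\times(S^2\setminus\operatorname{int}D^2)$. This removes the double points.

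Choose a PL triangulation $T_0$ of the manifold that contains a subdivision $P_0$ of $P$ as a full subcomplex. Subdivisions of $P$ are again piecewise hyperbolic, since radial projection in the hyperboloid model identifies affine simplices with hyperbolic ones.

Let $T$ be the barycentric subdivision of $T_0$. It is flag, and so are its links. Give the barycentre of a simplex $\tau$ the *colour* $\dim\tau$. Call the colours $0,1,2$ *low* and the colours $3,\dots,n$ *high*. Let $K$ be the 2-complex spanned by the low vertices. From now on $P$ carries its triangulation as a subcomplex of $K$. It is full in $T$.

For a high vertex $s$, let $K_s$ and $P_s$ be the subcomplexes of $K$ and $P$ spanned by the vertices adjacent to $s$. If $s$ is the barycentre of $\tau$, they are $K\cap\tau$ and $P\cap\tau$. Adjacent vertices of $T$ are barycentres of nested simplices, so:

**(N)** If $s,s'$ are adjacent high vertices, one of $K_s,K_{s'}$ contains the other.

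Since $P_0$ is full in $T_0$, each $P_s$ is empty or is a single subdivided simplex of $P_0$. At every vertex $v$ of $P$ the following hold.

**(L1)** Every cycle in $\operatorname{lk}(v,P)$ has length at least $2\pi$.

**(L2)** Let $s$ be a high vertex adjacent to $v$. An embedded edge path in $\operatorname{lk}(v,P)$ that joins distinct vertices of $\operatorname{lk}(v,P_s)$, and uses no edge of $\operatorname{lk}(v,P_s)$, has length at least $\pi$.

Condition (L1) follows from (F1). For (L2), suppose that $\operatorname{lk}(v,P_s)$ has more than one point. There are three cases.

* It is the whole link. Then there is no such path.
* It is an arc of length at most $\pi$. Then a subpath and a subarc form a cycle, and (L1) applies.
* It is the pair of directions at the midpoint of an edge of $P_0$. Then every embedded path between them has length $\pi$.

Both conditions persist when angles increase. Multiplying all sides of a hyperbolic triangle by a factor $\lambda<1$ strictly increases its angles. To see this, let $a,b,c$ be the sides, $\ell$ the semiperimeter, and $\alpha$ the angle opposite $a$. Then

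$$\tan^2\frac\alpha2=\frac{\sinh(\ell-b)\sinh(\ell-c)}{\sinh\ell\,\sinh(\ell-a)}.$$

The logarithmic derivative under scaling is $h(\ell-b)+h(\ell-c)-h(\ell)-h(\ell-a)$, where $h(t)=t\coth t$. The function $h$ is convex and increasing, so $h(\ell-b)+h(\ell-c)\le h(0)+h(a)<h(\ell-a)+h(\ell)$. The derivative is therefore negative.

Shrink all edge lengths of $P$ in this way. Give all other edges of $K$ one large common length. By fullness, a triangle of $K$ outside $P$ has at most one edge in $P$, so all triangles are nondegenerate.

Let $k=\mathbb Q(\sqrt2)$. Its two real embeddings make it dense in $\mathbb R^2$. Put

$$I=\operatorname{Vert}(K)\sqcup\{3,\dots,n\}.$$

After a small perturbation of the lengths, (L1) and (L2) still hold, and also:

**(A)** For every edge $vw$ of $K$, the number $c_{vw}=\cosh(\text{length of }vw)$ lies in $k$, and its Galois conjugate has absolute value less than $1/|I|$.

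We use this metric on $K$ and $P$ from now on.

## 4. A compatible family of hyperbolic manifolds

Let $V=k^I$, with basis $(e_i)$. Define a symmetric bilinear form by

$$\langle e_v,e_v\rangle=-1,\qquad\langle e_v,e_w\rangle=-c_{vw},\qquad\langle e_j,e_j\rangle=\sqrt2,$$

for vertices $v$ of $K$, edges $vw$ of $K$, and high colours $j$. All other products are zero. By (A), the conjugate form is negative definite. So the form is nondegenerate and anisotropic over $k$. Write $V_{\mathbb R}=V\otimes_k\mathbb R$.

Call $S\subset I$ *admissible* if $S\cap\operatorname{Vert}(K)$ is the vertex set of a nonempty simplex of $K$. Let $V_S$ be the real span of $\{e_i:i\in S\}$. For admissible $S$ it has signature $(|S|-1,1)$. Each simplex $\sigma$ of $K$ is isometric to

$$\Delta_\sigma=\Big\{x=\sum_{i\in\sigma}x_ie_i:\ x_i\ge0,\ \langle x,x\rangle=-1\Big\}.$$

Let $(a_i)$ be the dual basis, so that $\langle x,a_i\rangle=x_i$. Let $L$ be its span over $\mathcal O=\mathbb Z[\sqrt2]$. Fix an integer $d>0$ with $\langle L,L\rangle\subset d^{-1}\mathcal O$. For an integer $N\ge3$, let $\Gamma$ be the group of isometries of $L$ that act trivially on $L/NL$. It is torsion-free, by Minkowski's lemma.

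For admissible $S$, an *$S$-frame* is a tuple $\xi=(\xi_j)_{j\notin S}$ with

$$\xi_j\in a_j+NL,\qquad\langle\xi_j,\xi_l\rangle=\langle a_j,a_l\rangle\quad(j,l\notin S).$$

The *standard frame* is $(a_j)_{j\notin S}$. By Witt's theorem, $\xi^\perp\subset V_{\mathbb R}$ is isometric to $V_S$. Define

$$\widetilde Z_S=\{(\xi,x):\ \xi\text{ an }S\text{-frame},\ x\in\xi^\perp,\ \langle x,x\rangle=-1\},\qquad Z_S=\widetilde Z_S/\Gamma.$$

The space $\widetilde Z_S$ is a disjoint union of hyperbolic spaces. If $S$ is not admissible, put $Z_S=\emptyset$.

For $S'\subset S$, forgetting frame vectors gives a map $Z_{S'}\to Z_S$, and these maps are compatible with composition. For $\sigma\subset S$ and $x\in\Delta_\sigma$, let $z(x)\in Z_S$ be the class of $x$ with the standard frame. We write $S-i$ and $S-D$ for set differences.

**Proposition 4.1.** If $N$ is large enough, the following hold for every admissible $S$.

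(a) $Z_S$ is a closed, possibly disconnected, hyperbolic manifold of dimension $|S|-1$.

(b) If $S-i$ is admissible, $Z_{S-i}$ embeds in $Z_S$ as a totally geodesic hypersurface. It has a positive side, given locally by $\langle x,\xi_i\rangle>0$.

(c) For nonempty $D\subset S$ we have $\bigcap_{i\in D}Z_{S-i}=Z_{S-D}$, and the intersection is transverse. Two of these hypersurfaces that meet are orthogonal, with one exception. If $S$ contains a triangle $vww'$ with angle $\theta$ at $v$, the four quadrants between $Z_{S-w}$ and $Z_{S-w'}$ have angles $\theta$ or $\pi-\theta$. The $(+,+)$ quadrant has angle $\theta$.

(d) For each simplex $\sigma\subset S$, the map $z$ embeds $\Delta_\sigma$ in $Z_S$. We have $z(x)\in Z_{S-i}$ exactly when $x_i=0$. Near such a point, the simplex lies on the closed positive side of $Z_{S-i}$.

*Proof.* (a) Over $\mathbb C$, the tuples with a given nondegenerate Gram matrix form one closed orbit of the orthogonal group, by Witt's theorem. Apply (F5) after restricting scalars from $k$ to $\mathbb Q$. It follows that there are finitely many $\Gamma$-orbits of $S$-frames.

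The stabilizer of a frame $\xi$ is a torsion-free arithmetic subgroup of the orthogonal group of $\xi^\perp$. The form on $\xi^\perp$ is anisotropic over $k$ and has definite conjugate. So the stabilizer acts freely, properly and cocompactly on the hyperboloid in $\xi^\perp$.

(b), (c) Fix $(\xi,x)\in\widetilde Z_S$. Call $\eta$ an *$i$-wall* if $(\xi,\eta)$ is an $(S-i)$-frame and $\langle x,\eta\rangle=0$. Write $\bar\eta$ for the orthogonal projection of $\eta$ to $\xi^\perp$, and $\bar a_i$ for the orthogonal projection of $a_i$ to $V_S$.

Let $\eta$ be an $i$-wall and $\eta'$ a $j$-wall. Their products with the $\xi_l$ equal the products of $a_i,a_j$ with the $a_l$. Therefore

$$\langle\eta,\eta'\rangle-\langle a_i,a_j\rangle=\langle\bar\eta,\bar\eta'\rangle-\langle\bar a_i,\bar a_j\rangle.\tag{1}$$

Taking $\eta'=\eta$ shows that $\bar\eta$ has the same norm as $\bar a_i$.

The vectors $\bar\eta,\bar\eta'$ lie in the positive definite space $\xi^\perp\cap x^\perp$. By Cauchy–Schwarz, the right side of (1) is bounded independently of $N$, $\xi$ and $x$. The conjugate of the left side is bounded in the same way, because the conjugate form is definite. But the left side lies in $Nd^{-1}\mathcal O$, and nonzero elements of $\mathcal O$ have field norm of absolute value at least 1. So for large $N$ both sides of (1) vanish.

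For $i=j$ this gives $\langle\eta-\eta',\eta-\eta'\rangle=0$, so $\eta=\eta'$ by anisotropy. Thus the equivariant map $\widetilde Z_{S-i}\to\widetilde Z_S$ is injective. The vectors $\bar\eta$ give an invariant normal field. This proves (b).

Now suppose there is an $i$-wall $\eta_i$ for each $i\in D$. The normals $\bar\eta_i$ have the same Gram matrix as the $\bar a_i$, so this matrix is positive semidefinite. The $\bar a_i$ form a basis of the nondegenerate space $V_S\cap V_{S-D}^\perp$, so the matrix is positive definite. This gives transversality. It also forces $V_{S-D}$ to contain a negative vector, so $S-D$ is admissible. Since (1) vanishes, $\xi$ and the $\eta_i$ together form an $(S-D)$-frame. This proves the intersection formula.

Equality of the Gram matrices also shows that the angles are those between the coordinate half-spaces $x_i\ge0$ in the hyperboloid of $V_S$. These angles are as stated.

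(d) Let $\eta$ be an $i$-wall for the standard frame and a point $x\in\Delta_\sigma$. Then $\eta-\bar\eta=a_i-\bar a_i$, and $\bar\eta$ is a tangent vector of fixed length at a point of the compact set $\Delta_\sigma$. The conjugate of $\eta$ is also bounded. So $\eta$ lies in a finite subset of $L$ that does not depend on $N$. Since $\eta\equiv a_i \pmod{NL}$, we get $\eta=a_i$ for large $N$. This proves the assertions about $Z_{S-i}$.

Only finitely many isometries of $L$ fix the standard frame and move $\Delta_\sigma$ to meet itself. For large $N$, only the identity among them lies in $\Gamma$. So $z$ is injective. There are finitely many sets $S$, so one $N$ works for all of them. ∎

Fix such an $N$. Let $X_S$ be $Z_S$ cut open along all the hypersurfaces $Z_{S-i}$. It is a compact hyperbolic manifold with corners. A point of $X_S$ is a pair $(z,\varepsilon)$, where $z\in Z_S$ and $\varepsilon$ assigns a sign to each hypersurface through $z$.

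Each hypersurface $Z_{S-i}$ gives two facets of $X_S$, one for each sign. By (c), both are canonically isometric to $X_{S-i}$, and these isometries preserve the remaining signs.

## 5. The manifold $M$

### 5.1. Gluing

We will glue several copies of each piece so that all corners between two low facets become large, except the $(+,+)$ corners belonging to triangles of $P$.

Choose an odd prime $p$ such that $p\min(\theta,\pi-\theta)\ge2\pi$ for every angle $\theta$ of every triangle of $K$. For each triangle $\sigma$ of $K$, define a finite set $\Omega_\sigma$ with six involutions $u_i^\pm$, $i\in\{0,1,2\}$.

* If $\sigma\not\subset P$, let $\Omega_\sigma=\mathbb Z/p$ and $u_i^\pm(x)=2i-x$.
* If $\sigma\subset P$, let $\Omega_\sigma=\{*\}\sqcup(\mathbb Z/p\times\{1,2\})$. For $x\ne i$ put $u_i^\pm(x,l)=(2i-x,l)$. The involution $u_i^+$ fixes $*$ and exchanges $(i,1)$ with $(i,2)$. The involution $u_i^-$ exchanges $*$ with $(i,1)$ and fixes $(i,2)$.

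Each involution has exactly one fixed point.

Let $i\ne j$, let $\varepsilon,\delta$ be signs, and consider the orbits of $\langle u_i^\varepsilon,u_j^\delta\rangle$. One orbit is a path whose ends are the fixed points of the two involutions. The others are cycles. Each copy of $\mathbb Z/p$ lies in a single orbit, because the two reflections of $\mathbb Z/p$ generate a nonzero translation. Hence:

**(U)** Every orbit has at least $p$ elements, except for the path $\{*\}$, which occurs when $\sigma\subset P$ and $\varepsilon=\delta=+$.

For a simplex $\rho$ of $T$, let $S(\rho)\subset I$ consist of its low vertices and the colours of its high vertices. Suppose $\rho$ is an $n$-simplex. Let $\sigma(\rho)$ be its low triangle, and let $\rho^i$ be the other $n$-simplex containing the face opposite its vertex of colour $i$. Label the facets of $X_{S(\rho)}$ by pairs $(i,\varepsilon)$ consisting of a colour and a sign.

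For each $n$-simplex $\rho$ and each $\omega\in\Omega_{\sigma(\rho)}$, take a copy of $X_{S(\rho)}$. Call it the *chamber* $(\rho,\omega)$. Glue its facet $(i,\varepsilon)$ to the facet $(i,\varepsilon)$ of the following chamber:

* $(\rho^i,\omega)$, if $i$ is high;
* $(\rho,u_i^\varepsilon\omega)$, if $i$ is low and $u_i^\varepsilon\omega\ne\omega$;
* $(\rho^i,\omega')$, if $i$ is low and $u_i^\varepsilon\omega=\omega$, where $\omega'$ is the fixed point of $u_i^\varepsilon$ in $\Omega_{\sigma(\rho^i)}$.

This pairs up the facets. In every case both facets are copies of $X_{S(\rho\cap\rho^i)}$, and we glue by the identity. Let $M$ be the resulting compact space, with the length metric on each component.

To triangulate $M$, decompose the chambers into small convex polyhedra, take common refinements on shared faces, and cone off inductively. This makes $M$ a finite piecewise hyperbolic simplicial complex.

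### 5.2. Tangent cones

Let $y\in M$ be represented by $(z,\varepsilon)$ in the chamber $(\rho,\omega)$. Let $D$ be the set of colours of the hypersurfaces through $z$, and let $D_0$ be its subset of low colours. Let $\rho_0$ be the face of $\rho$ whose colours are those not in $D$.

By Proposition 4.1(c), $z\in Z_{S(\rho_0)}$ and $|D_0|\le2$. Also by (c), for every $n$-simplex $\rho'\supset\rho_0$, the hypersurfaces of $Z_{S(\rho')}$ through $z$ have exactly the colours in $D$.

The gluings preserve $(\rho_0,z,\varepsilon)$. So the representatives of $y$ are the points $(z,\varepsilon)$ in the chambers reached from $(\rho,\omega)$ by crossing facets $(i,\varepsilon_i)$ with $i\in D$. In each such chamber the tangent cone is

$$\mathbb R^{n-|D|}\times W\times[0,\infty)^{D\setminus D_0}.$$

Here $W$ is a point, a ray or a planar sector, according as $|D_0|$ is $0$, $1$ or $2$. The gluings are the identity on the first factor $T_zZ_{S(\rho_0)}$, and they preserve the colours of facets.

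Let $O$ be the orbit of $\omega$ under the involutions $u_i^{\varepsilon_i}$ with $i\in D_0$. Call $y$ *inner* if $D_0\ne\emptyset$ and none of these involutions has a fixed point in $O$. Otherwise call $y$ *outer*.

**Inner points.** Crossing a low facet changes only $\omega$, and crossing a high facet changes only $\rho$. Put $\rho_1=\rho_0\cup\sigma(\rho)$. The chambers at $y$ are the pairs $(\rho',\omega')$ with $\rho'\supset\rho_1$ and $\omega'\in O$. Hence

$$T_yM=\mathbb R^{n-|D|}\times W'\times C(\operatorname{lk}(\rho_1,T);\emptyset).\tag{2}$$

If $|D_0|=1$, then $W'$ is a line. If $|D_0|=2$, then $W'$ is the cone on a circle, and this circle has length at least $2\pi$ by (U).

**Outer points.** Every $n$-simplex $\rho'\supset\rho_0$ occurs. If $|D_0|\le1$, it contributes exactly one chamber.

If $D_0=\{i,j\}$, it contributes the chambers indexed by the path orbit in $\Omega_{\sigma(\rho')}$. Their sectors join to form a single sector, bounded by one facet of colour $i$ and one of colour $j$. These combined sectors are glued according to the adjacencies of the simplices $\rho'$.

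In either case,

$$T_yM=\mathbb R^{n-|D|}\times C(\Lambda;G),\qquad\Lambda=\operatorname{lk}(\rho_0,T),\quad G=\Lambda\cap K.\tag{3}$$

For both (2) and (3) we have used that a link in $T$ is a PL sphere, so that it is recovered by gluing its top simplices along their facets.

The graph $G$ has edges only when $|D_0|=2$. In that case $\rho_0$ has a unique low vertex $v$. By (U) and Proposition 4.1(c):

**(E)** An edge $ww'$ of $G$ has length at least $2\pi$, unless the triangle $vww'$ lies in $P$ and both low signs are $+$. In that case its length is the angle of $vww'$ at $v$.

**Proposition 5.1.** $M$ is a closed PL $n$-manifold, and it is locally CAT(−1).

*Proof.* By (2) and (3), the link of each point is, up to subdivision, a join of spheres with a link in $T$. So it is a PL $(n-1)$-sphere.

The cone (2) is a product of CAT(0) spaces, by (F1) and Lemma 2.1 with $G=\emptyset$. For (3), we check the hypotheses of Lemma 2.1. Hypothesis 3 follows from (N). If $G$ has no edges, the other two are trivial, so assume $|D_0|=2$.

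By (E), a cycle of length less than $2\pi$ in $G$ would be a cycle of the same length in $\operatorname{lk}(v,P)$. This contradicts (L1).

Suppose some $G_s$ is not $\pi$-convex. Then there is an embedded edge path of length less than $\pi$ that joins distinct vertices of $G_s$ and uses no edge of $G_s$. By (E), it is a path of the same length in $\operatorname{lk}(v,P)$. Its endpoints and $v$ are adjacent to $s$, so the endpoints lie in $\operatorname{lk}(v,P_s)$. None of its edges lies in $\operatorname{lk}(v,P_s)$, because an edge of $G$ with both endpoints adjacent to $s$ belongs to $G_s$. This contradicts (L2).

So all tangent cones are CAT(0), and (F1) applies. ∎

### 5.3. The embedding of $P$

**Proposition 5.2.** There is an injective map $\iota:P\to M$ that is locally an isometric embedding.

*Proof.* Identify each simplex $\sigma$ of $P$ with $\Delta_\sigma$, and let $x$ be an interior point of $\sigma$. Let $\iota(x)$ be the outer point with $\rho_0=\sigma$, with $z=z(x)$, and with all signs $+$. If $\sigma$ is a triangle, require also that $\omega=*$. By Proposition 4.1(d) and §5.2, this specifies exactly one point. The data $(\rho_0,z)$ recover $x$, so $\iota$ is injective.

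Let $\sigma$ be an edge or a triangle of $P$, and choose an $n$-simplex $\rho\supset\sigma$. For a triangle, take $\omega=*$. For an edge missing the low colour $i$, let $\omega$ be the fixed point of $u_i^+$. With these choices, the point $(z(x),+)$ of the chamber $(\rho,\omega)$ is outer for every $x$ in the closed simplex $\sigma$. So it represents $\iota(x)$. By Proposition 4.1(d), $\iota$ is therefore continuous and totally geodesic on each closed simplex.

At an interior point of any simplex $\sigma$ of $P$, the induced map of tangent cones is the product of $\mathbb R^{\dim\sigma}$ with the inclusions

$$C(\operatorname{lk}(\sigma,P))\subset C(G)\subset C(\Lambda;G).$$

By (E), the edges of $\operatorname{lk}(\sigma,P)$ keep their lengths in $G$, and all other edges of $G$ have length at least $2\pi$. So the first inclusion has convex image. The second has convex image by Lemma 2.1.

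Thus $\iota$ embeds tangent cones isometrically. Small balls in $P$ and $M$ are balls in the hyperbolic cones on the corresponding links, so $\iota$ is locally isometric. ∎

Replace $M$ by the component containing $\iota(P)$. By (F3), $\pi_1P$ is a quasiconvex subgroup of the torsion-free hyperbolic group $\pi_1M$. By (F4), $\widetilde M\cong\mathbb R^n$ and $\partial_\infty\widetilde M\cong S^{n-1}$. For $n\le7$, (F6) now completes the proof of Theorem B.

## 6. Smoothability for $n\ge8$

We transfer smoothability from $T$ to $M\times\mathbb R^m$ and apply (F6). Let $Y_\rho\subset M$ be the part covered by the chambers $(\rho,\omega)$ with $\rho$ fixed.

**Step 1: an atlas.** There is a finite atlas of open embeddings $\kappa_\alpha:U_\alpha\to T$ such that:

* for each $n$-simplex $\rho$, we have $\kappa_\alpha(y)\in\rho$ if and only if $y\in Y_\rho$;
* the transition maps are smooth on each closed simplex.

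To construct it, let $\Sigma$ be the closed set of points with $|D_0|=2$. At $y\notin\Sigma$, use normal coordinates in each chamber, on a small ball disjoint from $\Sigma$.

At $y\in\Sigma$, use Fermi coordinates $(b,r,\varphi)$ about the codimension-two face $\Sigma$ in each chamber, with normal coordinates for the foot point $b$. Rescale $\varphi$ linearly so that the sectors in a path orbit have total angle $\pi/2$, and those in a cyclic orbit have total angle $2\pi$.

By (2) and (3), these coordinates identify a neighbourhood of $y$ with a neighbourhood of the origin in $\mathbb R^{\dim\rho_1}\times C(\operatorname{lk}(\rho_1,T);\emptyset)$. Here we put $\rho_1=\rho_0$ at outer points. Identify this neighbourhood, affinely on each cell, with a neighbourhood of the barycentre of $\rho_1$ in $T$. The first property then holds.

Away from $\Sigma$, each $Y_\rho$ is a smooth hyperbolic manifold with corners, and all the charts are smooth coordinate systems on it. Along $\Sigma$, two charts differ by a smooth change of $b$ and an orthogonal map of the normal plane. This gives the second property.

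Every simplex of $T$ is the intersection of the $n$-simplices containing it. So the transition maps preserve all open simplices. Call a function on $M$ *smooth* if it is smooth on each simplex in these charts.

**Step 2: a submersion.** Realize $T$ linearly in a Euclidean space. Choose a smooth partition of unity $(\lambda_\alpha)$ subordinate to the atlas. All the points $\kappa_\alpha(y)$ lie in one open simplex, so $f=\sum\lambda_\alpha\kappa_\alpha$ maps $M$ to $T$.

Let $t_0,\dots,t_n$ be the barycentric coordinates on $T$, indexed by colour. On $Y_\rho$, the function $t_i\circ f$ vanishes exactly on the boundary face of colour $i$. It has positive inward derivative there, because each $t_i\circ\kappa_\alpha$ does.

Let $w\in\mathbb R^{n+1}$ act on each simplex of $T$ by $t_i\mapsto e^{w_i}t_i/\sum_je^{w_j}t_j$. Define

$$\Phi:\widehat M=M\times\mathbb R^{n+1}\to T,\qquad\Phi(y,w)=w\cdot f(y).$$

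On each $Y_\rho\times\mathbb R^{n+1}$ the differential of $\Phi$ is onto. Indeed, the $w$-directions span the tangent space of the open simplex containing $\Phi(y,w)$, and the $y$-directions supply the normal directions.

So the fibres of $\Phi$ are smooth $(n+1)$-manifolds, each contained in one stratum. Near a given point, choose a smooth map $h$ to $\mathbb R^{n+1}$ that restricts to coordinates on the fibre through that point. By the inverse function theorem, $(\Phi,h)$ is a face-preserving local diffeomorphism on each $Y_\rho\times\mathbb R^{n+1}$. Hence it is a local homeomorphism $\widehat M\to T\times\mathbb R^{n+1}$.

In these coordinates, the derivatives of a smooth function along the fibres are continuous on the whole chart, since they agree on common faces.

**Step 3: a normal bundle.** Define $g:\widehat M\to\mathbb R^l$ by

$$g(y,w)=\big((\lambda_\alpha(y),\ \lambda_\alpha(y)\kappa_\alpha(y))_\alpha,\ w\big).$$

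It immerses each fibre of $\Phi$. By Step 2, the normal spaces of the fibres form a continuous vector bundle $\nu$ over $\widehat M$. Consider the map

$$E(\nu)\to T\times\mathbb R^l,\qquad(\hat y,v)\mapsto(\Phi(\hat y),\ g(\hat y)+v).$$

By the inverse function theorem with a continuous parameter, it is a local homeomorphism near the zero section.

Since $T$ is smoothable, a neighbourhood of the zero section is smoothable. The total space $E(\nu)$ embeds as an open subset of this neighbourhood, so it is smoothable too.

Choose $\nu'$ with $\nu\oplus\nu'$ trivial. Then $E(\nu\oplus\nu')\cong M\times\mathbb R^m$ is the total space of a vector bundle over $E(\nu)$, so it is smoothable. By (F6), $M$ is smoothable. This completes the proof of Theorem B. ∎

## 7. Proof of Theorem A

We need a finite 2-complex whose links have large girth and a large spectral gap. Such complexes are known; see for example [CCKW, MR]. For completeness we give an explicit one, whose links are Wenger graphs [We].

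Let $q=11$. For $j\in\mathbb Z/3$, let $A_j$ be a copy of $\mathbb F_q\times\mathbb F_q^2\times\mathbb F_q^2$. Join $(x,u,w)\in A_j$ to $(x',u',w')\in A_{j+1}$ when

$$u-w'=x\,(x',x'^2).$$

Fill in all triangles of this tripartite graph, and let $P$ be a connected component.

**Lemma 7.1.** Every vertex link of $P$ is a $q$-regular graph with $2q^3$ vertices, girth at least 8, and second largest adjacency eigenvalue at most $\sqrt{2q}$.

*Proof.* By cyclic symmetry it suffices to consider a vertex of $A_0$. Its neighbours in $A_1$ are freely parametrized by $(x_1,u_1)$, and its neighbours in $A_2$ by $(x_2,w_2)$. Two such neighbours are adjacent exactly when $u_1=w_2+x_1(x_2,x_2^2)$.

So the link is the incidence graph between the points of $\mathbb F_q^3$ and the affine lines with direction $(1,y,y^2)$ for some $y\in\mathbb F_q$. It is bipartite and $q$-regular.

Two lines meet at most once, so there is no 4-cycle. A 6-cycle would give three coplanar lines with distinct directions. This is impossible by the Vandermonde determinant.

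Let $B$ be the point–line incidence matrix. Then $BB^{\mathsf T}$ is the sum of the translations by $t(1,y,y^2)$, over all $t,y\in\mathbb F_q$. Its eigenvalue on the character indexed by $(b_0,b_1,b_2)$ is

$$q\cdot\#\{y:\ b_0+b_1y+b_2y^2=0\}.$$

This is $q^2$ for the trivial character and at most $2q$ for every other character. ∎

Make every triangle of $P$ an equilateral hyperbolic triangle with angles $\pi/4$. By Lemma 7.1 and (F1), $P$ is locally CAT(−1). So $P$ is aspherical and $\pi_1P$ is torsion-free. Counting cells gives

$$\chi(P)=|\operatorname{Vert}P|\,(1-q^3+q^4/3)>1.$$

So $P$ is not contractible, and $\pi_1P$ is infinite.

The normalized spectral gap of each link is at least

$$\mu=1-\sqrt{2/q}>\tfrac12.$$

A finite 2-complex whose links are connected with gap greater than $1/2$ has a fundamental group with property (T) [Żu, BS]. So $\pi_1P$ has property (T).

The next lemma is a case of the theorems of Wang [Wa] and Izeki–Nayatani [IN], which use Garland's method. We include the proof.

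**Lemma 7.2.** If $H$ has finite index in $\pi_1P$, every isometric action of $H$ on a Hadamard manifold $\mathcal H$ has a fixed point.

*Proof.* Let $P'=\widetilde P/H$ and $m=2q^3$. The equivariant maps $f:\operatorname{Vert}\widetilde P\to\mathcal H$ form a complete Riemannian manifold $\mathcal H^{\operatorname{Vert}P'}$. On it define the smooth function

$$E(f)=\sum_{vw}d(f(v),f(w))^2,$$

where the sum has one term for each $H$-orbit of edges.

For a vertex $v$ and a neighbour $w$, put $y_w=\exp_{f(v)}^{-1}f(w)$. Let $\bar y_v$ be the mean of these $m$ vectors. The $v$-component of $\nabla E$ is $-2m\bar y_v$.

Nonpositive curvature gives $|y_w-y_{w'}|\le d(f(w),f(w'))$. The vectors $y_w$ lie in a Euclidean space, so Lemma 7.1 gives

$$\sum_{ww'\subset\operatorname{lk}v}d(f(w),f(w'))^2\ \ge\ \sum_{ww'\subset\operatorname{lk}v}|y_w-y_{w'}|^2\ \ge\ \mu q\Big(\sum_w|y_w|^2-m|\bar y_v|^2\Big).$$

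Sum over the vertices of $P'$. Each edge lies in $q$ links and has two endpoints, so

$$qE\ge\mu q\Big(2E-\frac{|\nabla E|^2}{4m}\Big).$$

It follows that $|\nabla\sqrt E|\ge c$ wherever $E>0$, where $c=\sqrt{m(2-1/\mu)}>0$.

Fix an equivariant map $f_0$. The function $\sqrt E+\frac c2\,d(\cdot,f_0)$ is continuous and proper, so it attains a minimum at some $f$. If $E(f)>0$, then $|\nabla\sqrt E|\le c/2$ at $f$, a contradiction. So $E(f)=0$. Then $f$ is constant, and its value is fixed by $H$. ∎

Now apply Theorem B to $P$ to obtain $M$. Part 1 of Theorem A follows from (F4). Part 2 holds for the subgroup $\pi_1P$.

For part 3, suppose that a finite-index subgroup $\Pi\le\pi_1M$ embeds in the fundamental group of a complete nonpositively curved Riemannian manifold. Then $\Pi$ acts freely by isometries on a Hadamard manifold. But $\Pi\cap\pi_1P$ has finite index in $\pi_1P$, so it is infinite, and it fixes a point by Lemma 7.2. This contradiction completes the proof of Theorem A. ∎
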